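# Geometrizing locally private inference beyond convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many individuals are needed to test a distribution $P_0$ against an arbitrary set $\mathcal P_1$ of alternatives under $\alpha$-local differential privacy, $\alpha\le1$. Let $\gamma$ be the largest distance between $P_0$ and $\mathcal P_1$, in maximum mean discrepancy, that a kernel bounded by one can produce. We prove that the optimal sample size for error probability $\delta$ is $\log(1/\delta)/(\alpha^2\gamma^2)$, to within universal constants and without any assumption on $\mathcal P_1$. The lower bound covers fully interactive protocols. It is attained in one round, with a shared seed, by sample means of binary responses. The same distances define a modulus of continuity for any functional on any model. For linear functionals on convex models it reduces to the total variation modulus of Rohde and Steinberger (2020). In general it determines the local size of honest confidence sets and the minimax estimation error at high confidence. In the latter problem, the gain from interaction is the gap between a sup-inf and an inf-sup. As examples, we find the exact orders for testing in Kolmogorov–Smirnov, Wasserstein and $L_p$ distance.

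## 1. Introduction

Local differential privacy allows a survey to be conducted by someone whom the respondents do not trust. Each individual randomizes their own datum, and only randomized messages are disclosed. The statistician must therefore design the questions as well as analyze the answers, and later questions may depend on earlier answers. A general theory should identify the feature of a problem that determines its difficulty, say which questions to ask, and explain when interaction is useful.

Duchi, Jordan and Wainwright (2018) obtained the first minimax rates in this setting. Rohde and Steinberger (2020) then developed a private counterpart of the theory of Donoho and Liu (1991). For a linear functional on a convex model, the rate is the total variation modulus of continuity, and a sample mean of binary responses attains it. Related results are due to Duchi and Ruan (2024) and, for testing two convex hypotheses, to Joseph, Mao, Neel and Roth (2019). Convexity is what provides a single question that separates two sets of distributions.

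Many basic problems are not convex. The alternative in a goodness-of-fit problem surrounds the null hypothesis, and total variation then gives the wrong rate. Such problems have been solved one at a time. Examples are identity testing on finite alphabets (Amin, Joseph and Mao, 2020; Berrett and Butucea, 2020; Acharya et al., 2022), testing of smooth densities (Dubois, Berrett and Butucea, 2023), and quadratic and additive functionals (Butucea, Rohde and Steinberger, 2023; Issartel, 2026). Moreover, interaction can reduce sample sizes exponentially (Kasiviswanathan et al., 2011; Joseph, Mao and Roth, 2020).

We show that one formula nevertheless solves every goodness-of-fit problem. For a positive semidefinite kernel $k$ with $k(x,x)\le1$ and a finite signed measure $\sigma$, put $\|\sigma\|_k^2=\iint k\,d\sigma\,d\sigma$. Define
$$
\gamma(P_0,\mathcal P_1)=\sup_k\ \inf_{P\in\mathcal P_1}\|P-P_0\|_k .
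$$
Our main result, Theorem 4.2, states that the number of individuals needed to test $P_0$ against $\mathcal P_1$ with both error probabilities at most $\delta$ is
$$
n\ \asymp\ \frac{\log(1/\delta)}{\alpha^2\,\gamma(P_0,\mathcal P_1)^2}. \tag{1.1}
$$
The constants are universal. The alternative need not be convex, dominated or of finite entropy.

The optimal test uses the binary channel of Rohde and Steinberger with a *random* functional parameter $\ell=\sin G$, where $G$ is a public Gaussian process. A group of individuals answers the question $\ell$, and their sample mean is compared with $\int\ell\,dP_0$. A majority vote over about $\log(1/\delta)$ groups decides. No amount of interaction improves on this by more than a constant factor. The key step, Theorem 4.1, chooses the covariance of $G$ by a fixed point equation, so that one bounded random function detects any given signed measure at the scale of its kernel norm.

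For an arbitrary functional $\theta$ on a model $\mathcal P$, we replace the total variation modulus by
$$
\omega(\varepsilon)=\sup_R\ \inf_k\ \operatorname{diam}\{\theta(P):P\in\mathcal P,\ \|P-R\|_k\le\varepsilon\}.
$$
Once $\log(1/\delta)$ exceeds an entropy of the model, the minimax error at confidence $1-\delta$ is given by $\omega$ at $\varepsilon\asymp\sqrt{\log(1/\delta)/(n\alpha^2)}$. Without interaction, the supremum and infimum are interchanged. At a fixed confidence level we do not obtain a complete characterization of estimation, and Remark 4.7 shows that $\omega$ alone cannot provide one.

The closest general results are as follows. Feldman (2017) characterizes statistical query complexity, which determines locally private sample sizes up to polynomial factors. Edmonds, Nikolov and Ullman (2020) approximately characterize the non-interactive estimation of linear queries by a factorization norm. Chen and Rakhlin (2025) bound general sequentially interactive problems by a private version of the decision-estimation coefficient of Foster et al. (2021), and $\omega$ is a kernel analogue of their coefficient. Their upper and lower bounds differ by the logarithm of the size of the model, which is polynomially large in nonparametric problems. Formula (1.1) has no such factor, and for two composite hypotheses we pay only for the smaller one. Our estimation theorem follows their estimation-to-decision approach and should be read as a refinement of it.

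Section 2 introduces the protocols and the geometric quantities. Section 3 contains the lower bounds, and Section 4 shows that they are attained. Section 5 gives tools for computing $\gamma$, which Section 6 applies to examples. Section 7 analyzes the interactive procedure used for composite problems. The remaining proofs are in the appendices.

## 2. Preliminaries and notation

The data $X_1,\dots,X_n$ are iid with law $P$ on $(\mathcal X,\mathcal F)$, where $\mathcal F$ is countably generated. Throughout,
$$
0<\alpha\le1,\qquad 0<\delta\le\tfrac18,\qquad \varepsilon_n=\sqrt{\frac{\log(1/\delta)}{n\alpha^2}} .
$$
We write $\sigma f=\int f\,d\sigma$ and $\|\sigma\|_1=|\sigma|(\mathcal X)$, so that $\|P-P'\|_1=2d_{TV}(P,P')$. Outside the examples, $C$ denotes a universal constant that may change from line to line.

### 2.1. Locally private protocols and minimax risk

A protocol defines a Markov kernel $Q$ from $\mathcal X^n$ to a standard Borel space of transcripts $Z$. It is *$\alpha$-private* if $Q(A|x)\le e^\alpha Q(A|x')$ for all events $A$ and all $x,x'$ that differ in one entry. Every transcript starts with a public seed $W$ that is independent of the data. We consider three nested classes of $\alpha$-private protocols.

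- *Non-interactive* (NI). Individual $i$ sends one message $Z_i$, drawn from a law that depends on $(X_i,W)$.
- *Sequentially interactive* (SI). This law may also depend on $Z_1,\dots,Z_{i-1}$.
- *Fully interactive* (FI). Individuals may speak any finite number of times, and the public past determines who speaks next. Given that past, the law of a message depends only on the speaker's datum. Privacy is required only of the whole transcript.

Fix $x_0\in\mathcal X$ and let $\lambda=Q(\cdot|x_0,\dots,x_0)$. By privacy, each $Q(\cdot|x)$ is equivalent to $\lambda$. Its density is the product of the conditional densities of the successive messages, which have jointly measurable versions. Collecting the factors by speaker gives
$$
Q(dz|x)=\prod_{i=1}^nq_i(z,x_i)\,\lambda(dz),\qquad e^{-\alpha}\le q_i\le e^{\alpha},\qquad q_i(\cdot,x_0)=1. \tag{2.1}
$$
The bounds hold $\lambda$-almost everywhere because $q_i(\cdot,x_i)$ is the density obtained by changing one datum. After truncation they hold everywhere. In the non-interactive case, $q_i$ depends on $z$ only through $(w,z_i)$. We write $M_P=QP^{\otimes n}$ for the law of the transcript.

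Let $\bullet$ be one of NI, SI, FI. For non-empty sets $\mathcal P_0,\mathcal P_1$, let $n^\bullet(\mathcal P_0,\mathcal P_1)$ be the least $n$ for which some protocol of that class admits a test with both error probabilities at most $\delta$. For a functional $\theta$ from $\mathcal P$ to a metric space $(\Theta,d)$, the minimax error is
$$
\mathcal M_n^\bullet=\inf\Big\{r:\ \sup_{P\in\mathcal P}M_P\big(d(\hat\theta,\theta(P))>r\big)\le\delta\ \text{ for some protocol and estimator }\hat\theta\Big\}.
$$
A confidence set is *honest* if it contains $\theta(P)$ with probability at least $1-\delta$ under every $P\in\mathcal P$. For $P_0\in\mathcal P$, let $\mathcal L_n^\bullet(P_0)$ be the infimum of all $r$ such that some honest set has diameter at most $r$ with $M_{P_0}$-probability at least $1-\delta$.

### 2.2. Kernel distances and moduli of continuity

Let $\mathcal K$ be the set of kernels $k(x,y)=\langle\phi(x),\phi(y)\rangle$, where $\phi$ is a measurable map into the unit ball of a separable Hilbert space. This set is closed under countable convex combinations. The seminorm $\|\sigma\|_k=\|\int\phi\,d\sigma\|$ is the maximum mean discrepancy of Gretton et al. (2012). It satisfies $\|\sigma\|_k\le\|\sigma\|_1$.

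From now on $k$ ranges over $\mathcal K$, also in the definition of $\gamma$, and $R$ ranges over all probability measures. For two composite hypotheses put
$$
\Gamma(\mathcal P_0,\mathcal P_1)=\inf_R\ \max\{\gamma(R,\mathcal P_0),\gamma(R,\mathcal P_1)\}.
$$
Let $\Delta(R,k,\varepsilon)$ be the diameter of $\{\theta(P):P\in\mathcal P,\ \|P-R\|_k\le\varepsilon\}$, taken to be zero for the empty set. Define
$$
\omega_R(\varepsilon)=\inf_k\Delta(R,k,\varepsilon),\qquad
\omega(\varepsilon)=\sup_R\omega_R(\varepsilon),\qquad
\bar\omega(\varepsilon)=\inf_k\sup_R\Delta(R,k,\varepsilon).
$$
These extend the modulus $\omega_{TV}(\varepsilon)=\sup\{d(\theta(P),\theta(P')):P,P'\in\mathcal P,\ d_{TV}(P,P')\le\varepsilon\}$ in the following sense. The proof is in Appendix A.

**Proposition 2.1.** *We always have $\omega_{TV}\le\omega\le\bar\omega$. If $\mathcal P$ is convex and dominated and $\theta:\mathcal P\to\mathbb R$ is linear, then also $\bar\omega(\varepsilon)\le\omega_{TV}(\varepsilon')$ for all $\varepsilon'>\varepsilon$.*

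## 3. A general lower bound

The lower bounds rest on the fact that every protocol defines a kernel that limits what the protocol can detect.

**Theorem 3.1.** *For every fully interactive protocol and every $R$ there is a $k\in\mathcal K$ such that*
$$
\mathrm{KL}(M_R\,\|\,M_P)\le14\,n\alpha^2\,\|P-R\|_k^2\qquad\text{for all probability measures }P.
$$
*If the protocol is non-interactive, $k$ can be chosen independently of $R$.*

Similar quadratic forms appear for more restricted protocols in Duchi, Jordan and Wainwright (2018), Acharya, Canonne and Tyagi (2020) and Edmonds, Nikolov and Ullman (2020). The use of the product structure (2.1) comes from communication complexity; see Braverman et al. (2016) and Joseph et al. (2019).

*Proof.* Write $Pq_i$ for the function $z\mapsto\int q_i(z,x)P(dx)$ and put $L_i=Pq_i/Rq_i$. By (2.1), $dM_P/dM_R=\prod_iL_i$. The measure $L_iM_R$ is the law of the transcript when $X_i\sim P$ and all other data have law $R$. Hence $\int L_i\,dM_R=1$, and
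$$
\mathrm{KL}(M_R\|M_P)=\sum_i\int(L_i-1-\log L_i)\,dM_R .
$$
Let $u_i=(q_i-\cosh\alpha)/\sinh\alpha$, which takes values in $[-1,1]$. From $t-1-\log t\le(t-1)^2/(2\min(t,1))$ we get
$$
L_i-1-\log L_i\le\tfrac12e^{2\alpha}\big((P-R)q_i\big)^2=\tfrac18(e^{2\alpha}-1)^2\big((P-R)u_i\big)^2\le5.11\,\alpha^2\big((P-R)u_i\big)^2 .
$$
The first claim follows with
$$
k(x,y)=\frac1n\sum_i\int u_i(z,x)\,u_i(z,y)\,M_R(dz).
$$
For a non-interactive protocol, the law of $(W,Z_i)$ under $M_R$ has density $Rq_i\le e$ with respect to its law under $\lambda$. We may then replace $M_R$ by $\lambda$ in the definition of $k$, since $5.11\,e<14$. ∎

**Corollary 3.2.** *With $\gamma=\gamma(P_0,\mathcal P_1)$ and $\Gamma=\Gamma(\mathcal P_0,\mathcal P_1)$,*
$$
n^{\rm FI}(\{P_0\},\mathcal P_1)\ge\frac{\log(1/\delta)}{144\,\alpha^2\gamma^2},\qquad
n^{\rm FI}(\mathcal P_0,\mathcal P_1)\ge\frac{\log(1/\delta)}{144\,\alpha^2\Gamma^2}.
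$$
*Moreover,*
$$
\mathcal L_n^{\rm FI}(P_0)\ge\omega_{P_0}(\varepsilon_n/12),\qquad
\mathcal M_n^{\rm FI}\ge\tfrac12\omega(\varepsilon_n/12),\qquad
\mathcal M_n^{\rm NI}\ge\tfrac12\bar\omega(\varepsilon_n/12).
$$

*Proof.* Fix a protocol and $R$, take $k$ from Theorem 3.1, and let $B=\{P:\|P-R\|_k\le\varepsilon_n/12\}$. Data processing gives $\mathrm{KL}(M_R\|M_P)\ge M_R(A)\log(1/M_P(A))-\log2$. Since $\log2\le\frac13\log(1/\delta)$,
$$
P\in B,\quad M_P(A)\le\delta\quad\Longrightarrow\quad M_R(A)\le\tfrac13+\tfrac{14}{144}<\tfrac7{16}. \tag{3.1}
$$

Suppose a test has errors at most $\delta$. Then $B$ cannot meet both hypotheses, for otherwise acceptance and rejection would both have $M_R$-probability below $1/2$. Thus $\gamma(R,\mathcal P_j)\ge\varepsilon_n/12$ for a hypothesis $\mathcal P_j$ that $B$ misses. This proves the second bound, and the choice $R=P_0$ proves the first.

Suppose an estimator has error at most $r$ with probability $1-\delta$, and let $P,P'\in B\cap\mathcal P$. By (3.1), for some transcript it is within $r$ of both $\theta(P)$ and $\theta(P')$. Hence $\Delta(R,k,\varepsilon_n/12)\le2r$. In the non-interactive case $k$ does not depend on $R$.

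Finally take $R=P_0$. Since $\frac7{16}+\frac7{16}+\frac18=1$, a confidence set as in the definition of $\mathcal L_n^{\rm FI}(P_0)$ has, for some transcript, diameter at most $r$ and contains both $\theta(P)$ and $\theta(P')$. ∎

## 4. Attainability of lower bounds

All our procedures use the binary channel of Rohde and Steinberger (2020). Let $z_0=(e^\alpha+1)/(e^\alpha-1)$, so that $2\le z_0\le2.2/\alpha$. For $|u|\le1$, let $B_u$ be the law on $\{-z_0,z_0\}$ with mean $u$. An individual *answers the question* $\ell:\mathcal X\to[-1,1]$ by sending $Z_i\sim B_{\ell(X_i)}$. This is $\alpha$-private because $(z_0+1)/(z_0-1)=e^\alpha$. If $X_i\sim P$, the answer has law $B_{P\ell}$.

### 4.1. From kernels to binary channels

A centered Gaussian process $G$ with covariance $k$ would be an ideal question, because $\sigma G$ is normal with variance $\|\sigma\|_k^2$. But $G$ is unbounded. Truncating it at a fixed level produces an error that can be of order $\|\sigma\|_1$, far above $\|\sigma\|_k$. We avoid this by enlarging the kernel until it dominates its own error.

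**Theorem 4.1.** *Let $W$ be a sequence of independent standard normal variables. For every $k\in\mathcal K$ there is a jointly measurable function $(w,x)\mapsto\ell^k_w(x)\in[-1,1]$ such that, for every finite signed measure $\sigma$,*
$$
\Pr\Big(|\sigma\ell^k_W|\ge\frac{\|\sigma\|_k}{100}\Big)\ge\frac34 .
$$

Preprocessing a kernel by a power series is Krivine's (1977) device for Grothendieck's inequality. The statement is in the spirit of the factorization theorems of Maurey (1974), and sines of Gaussian variables are the random features of Rahimi and Recht (2007).

*Proof.* Appending the coordinate $\sqrt{1-\|\phi(x)\|^2}$ to $\phi$ can only increase $\|\sigma\|_k$. We may therefore assume $k(x,x)=1$.

Let $\tau=0.03$. Define $g_0=0$ and
$$
g_{m+1}(t)=\tfrac\tau2\,t+\tau^{-2}\big(\sinh g_m(t)-g_m(t)\big).
$$
The function $\sinh t-t$ has non-negative Taylor coefficients. By induction, the Taylor coefficients of $g_m$ are non-negative and non-decreasing in $m$. Since $\sinh t-t\le t^3/5$ on $[0,1]$, induction also gives $g_m(1)\le\tau$. Hence $g_m$ converges uniformly on $[-1,1]$ to a series $g(t)=\sum_jb_jt^j$ with $b_j\ge0$, $b_1\ge\tau/2$ and $v:=g(1)\le\tau$. It satisfies
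$$
\sinh g(t)-g(t)=\tau^2\big(g(t)-\tfrac\tau2\,t\big). \tag{4.1}
$$

The kernel $\kappa(x,y)=g(k(x,y))$ has the feature map $\Phi=\bigoplus_j\sqrt{b_j}\,\phi^{\otimes j}$ and constant diagonal $v$. Let $\Phi_m$ be the coordinates of $\Phi$ in an orthonormal basis. Put $G(x)=\sum_mW_m\Phi_m(x)$ where the series converges, and $G(x)=0$ elsewhere. Then $G$ is a jointly measurable centered Gaussian process with covariance $\kappa$. We set
$$
\ell^k_W=\sin G,\qquad D=e^{v/2}\sin G-G .
$$
The Gaussian characteristic function and integration by parts give
$$
\mathbb E[\sin G(x)\sin G(y)]=e^{-v}\sinh\kappa(x,y),\qquad \mathbb E[G(x)\sin G(y)]=e^{-v/2}\kappa(x,y).
$$
Thus $D$ has covariance $\sinh\kappa-\kappa$, which by (4.1) equals $\tau^2(\kappa-\frac\tau2k)$.

Now fix $\sigma$ and let $s=\|\sigma\|_\kappa$, so that $s\ge\sqrt{\tau/2}\,\|\sigma\|_k$. We may assume $s>0$. The series for $G$ converges in $L_2(\Pr\otimes|\sigma|)$, so $\sigma G\sim N(0,s^2)$. By Fubini's theorem, $\mathbb E(\sigma D)^2\le\tau^2s^2$. Therefore
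$$
\Pr(|\sigma G|<s/5)\le0.16,\qquad\Pr(|\sigma D|>s/10)\le100\tau^2=0.09 .
$$
Outside these two events,
$$
|\sigma\ell^k_W|=e^{-v/2}|\sigma G+\sigma D|\ge\tfrac1{10}e^{-\tau/2}\sqrt{\tau/2}\,\|\sigma\|_k\ge\|\sigma\|_k/100 .\qquad∎
$$

### 4.2. Optimality of sample means for goodness of fit

**Theorem 4.2.** *For every $P_0$ and every non-empty $\mathcal P_1$, with $\gamma=\gamma(P_0,\mathcal P_1)$,*
$$
\frac{\log(1/\delta)}{144\,\alpha^2\gamma^2}\ \le\ n^{\rm FI}(\{P_0\},\mathcal P_1)\ \le\ n^{\rm NI}(\{P_0\},\mathcal P_1)\ \le\ C\,\frac{\log(1/\delta)}{\alpha^2\gamma^2}.
$$

*Proof.* Only the last inequality remains, and we may assume $\gamma>0$. A *poll* with parameters $(R,k,\beta)$, $0<\beta\le2$, is the following experiment. Draw $\ell=\ell^k_W$ with a fresh seed. Let $\lceil12(400z_0/\beta)^2\rceil$ new individuals answer $\ell$. *Accept* if their sample mean satisfies $|\bar Z-R\ell|\le\beta/200$.

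By Chebyshev's inequality, given $W$, we have $|\bar Z-P\ell|\le\beta/400$ with probability at least $11/12$. Together with Theorem 4.1, this gives
$$
\Pr(\text{accept})\le\tfrac14+\tfrac1{12}=\tfrac13\qquad\text{if }\|P-R\|_k\ge\beta, \tag{4.2}
$$
$$
\Pr(\text{accept})\ge\tfrac{11}{12}-\Pr\big(|(P-R)\ell|>\beta/400\big)\qquad\text{for every }P. \tag{4.3}
$$
Take $R=P_0$, $\beta=\gamma/2$, and a kernel with $\|P-P_0\|_k\ge\beta$ on $\mathcal P_1$. Run $\lceil18\log(1/\delta)\rceil$ independent polls and follow the majority. By Hoeffding's inequality, both errors are at most $\delta$. ∎

The shared seed cannot be dropped, as is already known for uniformity testing (Acharya, Canonne and Tyagi, 2020). The theorem also gives the local modulus an exact meaning at every confidence level.

**Corollary 4.3.** *For every model, every functional and every $P_0\in\mathcal P$,*
$$
\omega_{P_0}(\varepsilon_n/12)\le\mathcal L_n^{\rm FI}(P_0)\le\mathcal L_n^{\rm NI}(P_0)\le\omega_{P_0}(C\varepsilon_n).
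$$

*Proof.* For any $k$, let $B=\{P\in\mathcal P:\|P-P_0\|_k\le C\varepsilon_n\}$. If $C$ is large, then $n$ individuals suffice to test $P_0$ against $\mathcal P\setminus B$. Report $\theta(B)$ if the test accepts, and $\Theta$ otherwise. Now optimize over $k$. ∎

### 4.3. A general attainability result

In composite problems the appropriate kernel depends on a center $R$, which has to be learned. We measure the cost of learning it as follows.

Let $H(\mathcal P,\varepsilon)$ be the infimum of all $h$ with this property: there are a Markov kernel $a\mapsto S_a$ into $\mathcal X$, a prior $\Lambda$ on the index $a$, and for each $P\in\mathcal P$ a law $\Lambda_P$ on the index, such that
$$
\mathrm{KL}(\Lambda_P\|\Lambda)\le h,\qquad\sup_{|\ell|\le1}\int(S_a\ell-P\ell)^2\,\Lambda_P(da)\le\varepsilon^2. \tag{4.4}
$$
A uniform prior on an $\varepsilon$-net shows that $H(\mathcal P,\varepsilon)$ is at most the metric entropy of $\mathcal P$ in $\|\cdot\|_1$. Taking for $S_a$ the empirical measure of $a\in\mathcal X^m$, with $m=\lceil\varepsilon^{-2}\rceil$, gives
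$$
H(\mathcal P,\varepsilon)\le\inf_\Lambda\sup_{P\in\mathcal P}\mathrm{KL}(P^{\otimes m}\|\Lambda)\le mK,\qquad K:=\inf_\mu\sup_{P\in\mathcal P}\mathrm{KL}(P\|\mu). \tag{4.5}
$$
The remaining statements of this section are proved in Appendix A.

**Theorem 4.4.** *For all non-empty $\mathcal P_0,\mathcal P_1$ with $\Gamma=\Gamma(\mathcal P_0,\mathcal P_1)>0$,*
$$
\frac{\log(1/\delta)}{144\,\alpha^2\Gamma^2}\le n^{\rm FI}(\mathcal P_0,\mathcal P_1)\le n^{\rm SI}(\mathcal P_0,\mathcal P_1)\le C\,\frac{\log(1/\delta)+\min_jH(\mathcal P_j,10^{-4}\Gamma)}{\alpha^2\Gamma^2}.
$$

**Theorem 4.5.** *Let $\mathcal P$ and $\theta$ be arbitrary. If $n\alpha^2\varepsilon^2\ge100\,(H(\mathcal P,\varepsilon)+\log(1/\delta))$, then*
$$
\mathcal M_n^{\rm SI}\le\omega(1000\varepsilon),\qquad\mathcal M_n^{\rm NI}\le\bar\omega(1000\varepsilon).
$$

**Corollary 4.6.** *If $\log(1/\delta)\ge H(\mathcal P,\varepsilon_n)$, then*
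$$
\tfrac12\omega(\varepsilon_n/12)\le\mathcal M_n^{\rm FI}\le\mathcal M_n^{\rm SI}\le\omega(C\varepsilon_n),\qquad
\tfrac12\bar\omega(\varepsilon_n/12)\le\mathcal M_n^{\rm NI}\le\bar\omega(C\varepsilon_n).
$$
*For arbitrary $\delta\le1/8$, the upper bounds hold with $\varepsilon_n+(K/(n\alpha^2))^{1/4}$ in place of $\varepsilon_n$.*

If $\delta=\exp(-n\alpha^2\varepsilon^2)$ with $\varepsilon$ fixed, the condition holds for all large $n$ whenever $\mathcal P$ is totally bounded or $K<\infty$. On such models the two moduli determine the optimal error exponents of all estimation problems, up to universal constants in the exponent and in the error. In this sense, full interaction gains nothing over sequential interaction.

**Remark 4.7.** The entropy term cannot be omitted, even for two-valued functionals. For every $m$ there are hypotheses with $\Gamma\ge1/3$ and $H\le2m$ for which $n^{\rm FI}\ge m/(C\alpha^2)$. The gap between the two moduli can also be arbitrarily large: for every $m$ there is a problem with $\omega(1/3)=0$ and $\bar\omega(m^{-1/2})=2$.

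In finite dimensions the entropy term can be removed. Call a model *$D$-doubling* if each of its total variation balls of radius $r$ is covered by $D$ balls of radius $r/8$ with centers in the model.

**Proposition 4.8.** *There is a constant $C_D$, depending only on $D$, such that the following holds.*

*(i) If $\mathcal P_0$ is $D$-doubling and $\mathcal P_1$ is arbitrary, then $n^{\rm FI}$ and $n^{\rm SI}$ are within a factor $C_D$ of $\alpha^{-2}\log(1/\delta)\sup_{P_0\in\mathcal P_0}\gamma(P_0,\mathcal P_1)^{-2}$.*

*(ii) If $\mathcal P$ is $D$-doubling, then every functional satisfies $\frac12\omega_{TV}(\varepsilon_n/12)\le\mathcal M_n^{\rm FI}\le\mathcal M_n^{\rm SI}\le\omega_{TV}(C_D\varepsilon_n)$.*

## 5. Constructing rate optimal kernels

By Theorem 4.2, a goodness-of-fit problem is solved once $\gamma$ is known. Any kernel gives a lower bound on $\gamma$ and an explicit test. Any prior $\Pi$ on $\mathcal P_1$ gives the upper bound
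$$
\gamma^2\le\sup_k\int\|P-P_0\|_k^2\,\Pi(dP). \tag{5.1}
$$
On a finite alphabet these two methods always meet. Let $\Sigma_\Pi=\int(P-P_0)(P-P_0)^\top d\Pi$. The minimax theorem and semidefinite duality give
$$
\gamma^2=\inf_\Pi\ \min\{\operatorname{tr}A:\ A\text{ diagonal},\ A\succeq\Sigma_\Pi\}.
$$
If $\mathcal P_1$ is also finite, an optimal kernel is the solution of a semidefinite program.

On the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with uniform law $U$, it is natural to use the kernels
$$
k_w(x,y)=\sum_{\xi\in\mathbb Z^d}w_\xi\cos\big(2\pi\xi\cdot(x-y)\big),\qquad\|\sigma\|_{k_w}^2=\sum_\xi w_\xi|\hat\sigma(\xi)|^2,
$$
where $w$ is a probability vector. The next lemma supplies matching priors.

**Lemma 5.1.** *(i) Let $f$ be a random element of $L_2(\mathbb T^d)$ with finitely many values. If all translates of $(1+f)U$ belong to $\mathcal P_1$, then $\gamma(U,\mathcal P_1)^2\le\sup_\xi\mathbb E|\hat f(\xi)|^2$.*

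*(ii) On any sample space, suppose that the empirical measure of $m$ draws from $P_0$ belongs to $\mathcal P_1$ with probability at least $1/2$. Then $\gamma(P_0,\mathcal P_1)^2\le2/m$.*

*Proof.* (i) Let $\phi_j$ be the coordinates of the feature map of $k$. By Parseval's identity,
$$
\int\|f(\cdot-u)U\|_k^2\,du=\sum_\xi|\hat f(\xi)|^2\sum_j|\hat\phi_j(\xi)|^2,\qquad\sum_{\xi,j}|\hat\phi_j(\xi)|^2\le1 .
$$
Take expectations and use (5.1).

(ii) For every $k$, the empirical measure $P_m$ satisfies $\frac12\inf_{P\in\mathcal P_1}\|P-P_0\|_k^2\le\mathbb E\|P_m-P_0\|_k^2\le1/m$. ∎

## 6. Examples

Let $P_0$ be uniform on the unit cube of dimension $d$. We consider three kinds of alternatives at distance at least $\rho$. The first two consist of all laws that are $\rho$-far in Kolmogorov–Smirnov distance or in Wasserstein distance $W_1$. The third consists of the periodic densities $1+f$ with $f$ in a fixed Hölder ball of order $s>0$ and $\|f\|_p\ge\rho$. Put $p^*=2+d/s$.

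**Theorem 6.1.** *For small $\rho$, the order of $\gamma^{-2}$ is as in Table 1. The constants depend only on $d$, $s$, $p$ and the radius of the Hölder ball.*

| Distance | Case | $d_{TV}(P_0,\mathcal P_1)^{-2}$ | $\gamma^{-2}$ |
|---|---|---|---|
| Kolmogorov–Smirnov | $d\ge1$ | $\rho^{-2}$ | $\rho^{-2}\log^{2d}(1/\rho)$ |
| $W_1$ | $d=1$ | $\rho^{-2}$ | $\rho^{-2}$ |
| $W_1$ | $d=2$ | $\rho^{-2}$ | $\rho^{-2}\log(1/\rho)$ |
| $W_1$ | $d\ge3$ | $\rho^{-2}$ | $\rho^{-d}$ |
| $L_p$ | $1\le p<p^*$ | $\rho^{-2(s+d)/(s+d/p)}$ | $\rho^{-p^*}$ |
| $L_p$ | $p=p^*$ | $\rho^{-p^*}$ | $\rho^{-p^*}\log(1/\rho)$ |
| $L_p$ | $p^*<p\le\infty$ | $\rho^{-2(s+d)/(s+d/p)}$ | $\rho^{-2(s+d)/(s+d/p)}$ |

*Table 1. The optimal sample size, with or without interaction, is $\alpha^{-2}\log(1/\delta)$ times the last column. The third column is the elementary two-point bound, shown for comparison.*

The Kolmogorov–Smirnov problem has sample size $\rho^{-2}$ without privacy, so privacy costs exactly a factor $\alpha^{-2}\log^{2d}(1/\rho)$. For smooth alternatives, the classical change of regime at $p=2$ (Ingster and Suslina, 2003) moves to $p^*$, where a logarithm appears. For $d=1$ and $p\in\{1,2\}$, the exponent agrees with the sequentially interactive results of Dubois, Berrett and Butucea (2023) and Butucea, Rohde and Steinberger (2023). Logarithmic costs for *estimating* distribution functions were found by Edmonds, Nikolov and Ullman (2020) and Liu, Chang and Hu (2026).

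The same computations apply to estimation over the Hölder ball. For the quadratic functional $\int(1+f)^2$, the case $p=2$ gives $\omega(\varepsilon)\gtrsim\varepsilon^{4s/(2s+d)}$. The error is therefore at least of order $(n\alpha^2)^{-2s/(2s+d)}$ under full interaction. For $d=1$ this is the nonparametric exponent of Butucea, Rohde and Steinberger.

For the density itself in $L_2$, the kernels of Appendix B give $\bar\omega(\varepsilon)\lesssim\varepsilon^{2s/(2s+d)}$. If the densities are bounded away from zero, the middle term of (4.5) is $O(m^{d/(2s+d)})$ (Yang and Barron, 1999). Theorem 4.5 then returns the known rate $(n\alpha^2)^{-s/(2s+2d)}$.

## 7. Studying the tracking procedure

Theorems 4.4 and 4.5 use a procedure that updates a posterior and always asks the question suited to the current posterior mean. It combines the estimation-to-decision principle with the classical information bound for Bayes mixtures; see Yang and Barron (1999).

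Given any map $R\mapsto k_R\in\mathcal K$, put
$$
V(P,R)=\mathbb E\big((P-R)\ell^{k_R}_W\big)^2 .
$$

**Proposition 7.1.** *Let $T\ge100\,(H(\mathcal P,\varepsilon)+\log(1/\delta))/(\alpha^2\varepsilon^2)$. There is a sequentially interactive protocol on $T$ individuals that produces probability measures $R_1,\dots,R_T$ from a fixed countable set, such that under each $P\in\mathcal P$, with probability at least $1-\delta$,*
$$
\frac1T\sum_{t=1}^TV(P,R_t)\le16\,\varepsilon^2 .
$$
*If $k_R$ does not depend on $R$, the protocol is non-interactive.*

*Proof.* Choose $S_a,\Lambda,\Lambda_P$ as in (4.4), with $h\le H(\mathcal P,\varepsilon)+1$. The probability measures dominated by $\int S_a\,\Lambda(da)$ are separable in $\|\cdot\|_1$. Fix a dense sequence of them, and start with $\Lambda_1=\Lambda$. Step $t$ is as follows.

1. Put $\tilde R_t=\int S_a\,\Lambda_t(da)$. Let $R_t$ be the first member of the sequence with $\|R_t-\tilde R_t\|_1\le\varepsilon$.
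2. Individual $t$ answers $\ell_t=\ell_{W_t}^{k_{R_t}}$, where $W_t$ is a fresh seed.
3. Update $\Lambda_{t+1}(da)\propto B_{S_a\ell_t}(Z_t)\,\Lambda_t(da)$.

Total variation is a supremum over a countable algebra, so $R_t$ is measurable. Only countably many kernels occur, so the protocol is measurable.

Let $\tilde V_t$ be the conditional expectation of $((P-\tilde R_t)\ell_t)^2$ given the first $t-1$ steps, and put
$$
\Xi=\sum_{t=1}^T\log\frac{B_{P\ell_t}(Z_t)}{B_{\tilde R_t\ell_t}(Z_t)} .
$$
We have $d_{TV}(B_u,B_v)=|u-v|/(2z_0)$. The Hellinger affinity of $B_u$ and $B_v$ is therefore at most $1-(u-v)^2/(8z_0^2)$. Successive conditioning gives $\mathbb E\exp\big(-\Xi/2+\sum_t\tilde V_t/(8z_0^2)\big)\le1$. Hence, with probability at least $1-\delta/2$,
$$
\sum_t\tilde V_t\le4z_0^2\,\Xi+8z_0^2\log(2/\delta). \tag{7.1}
$$

Since $B_u$ is affine in $u$, the normalizing constants of the updates telescope:
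$$
\prod_tB_{\tilde R_t\ell_t}(Z_t)=\int\prod_tB_{S_a\ell_t}(Z_t)\,\Lambda(da).
$$
A change of measure to $\Lambda_P$ and Jensen's inequality yield
$$
\Xi\le h+\sum_tY_t,\qquad Y_t=\int\log\frac{B_{P\ell_t}(Z_t)}{B_{S_a\ell_t}(Z_t)}\,\Lambda_P(da).
$$
Next, $\chi^2(B_u\|B_v)=(u-v)^2/(z_0^2-v^2)\le2(u-v)^2/z_0^2$. By Jensen's inequality and (4.4), the conditional expectation of $e^{Y_t}$ given the past and $W_t$ is at most $1+2\varepsilon^2/z_0^2$. So with probability at least $1-\delta/2$,
$$
\Xi\le h+2T\varepsilon^2/z_0^2+\log(2/\delta). \tag{7.2}
$$

We have $4z_0^2\le20/\alpha^2$ and $1+3\log(2/\delta)\le5\log(1/\delta)$. Thus (7.1) and (7.2) give
$$
\frac1T\sum_t\tilde V_t\le8\varepsilon^2+\frac{4z_0^2\,(h+3\log(2/\delta))}T\le9\varepsilon^2 .
$$
Finally $|(R_t-\tilde R_t)\ell_t|\le\varepsilon$, and Minkowski's inequality completes the proof. ∎

## Appendix A. Proofs for Sections 2 and 4

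**Proof of Proposition 2.1.** If $d_{TV}(P,P')\le\varepsilon$, then both measures lie within $\varepsilon$ of $R=(P+P')/2$ for every kernel. Hence $\omega_{TV}\le\omega$. The inequality $\omega\le\bar\omega$ is immediate.

The last claim follows from the separation argument of Rohde and Steinberger. For $r>\omega_{TV}(\varepsilon')$, the set $\{P-P':P,P'\in\mathcal P,\ \theta(P)-\theta(P')\ge r\}$ is convex and misses the $L_1$-ball of radius $2\varepsilon'$. By the Hahn–Banach theorem, some $|\ell|\le1$ satisfies $\sigma\ell\ge2\varepsilon'$ on this set. For $k(x,y)=\ell(x)\ell(y)$, two members of an $\varepsilon$-ball have $|(P-P')\ell|\le2\varepsilon$. Their functional values therefore differ by less than $r$. ∎

**Proof of Theorem 4.4.** By symmetry, it suffices to prove the upper bound with $H(\mathcal P_0,\cdot)$. Let $\beta=\Gamma/2$. For each $R$ choose $j(R)\in\{0,1\}$ and $k_R$ such that $\|P-R\|_{k_R}\ge\beta$ on $\mathcal P_{j(R)}$. Apply Proposition 7.1 to $\mathcal P_0$, with $\varepsilon=\beta/5000$ and $\delta/2$.

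Then cast $\lceil18\log(2/\delta)\rceil$ independent votes and follow the majority. A vote draws $t$ uniformly from $\{1,\dots,T\}$. It is for $\mathcal P_0$ if $j(R_t)=1$ and a poll with parameters $(R_t,k_{R_t},\beta)$ accepts.

Condition on $R_1,\dots,R_T$. If $P\in\mathcal P_1$, then by (4.2) a vote is for $\mathcal P_0$ with probability at most $1/3$.

Let $P\in\mathcal P_0$, and suppose the event of Proposition 7.1 holds. By Markov's inequality, over the choice of $t$ and $\ell$,
$$
\pi:=\Pr\big(|(P-R_t)\ell|>\beta/400\big)\le16\,(400/5000)^2<\tfrac3{28}.
$$
If $j(R_t)=0$, then $\|P-R_t\|_{k_{R_t}}\ge\beta$. Theorem 4.1 therefore gives $\Pr(j(R_t)=0)\le\frac43\pi$. By (4.3), a vote is for $\mathcal P_0$ with probability at least $\frac{11}{12}-\frac73\pi\ge\frac23$. Hoeffding's inequality finishes the proof. ∎

**Proof of Theorem 4.5.** Fix $\eta>0$. Choose $k_R$ with $\Delta(R,k_R,1000\varepsilon)\le\omega(1000\varepsilon)+\eta$, and apply Proposition 7.1 with $T=n$.

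By Theorem 4.1, $V(P,R)\ge\frac34\,10^{-4}\|P-R\|_{k_R}^2$. Thus $\|P-R_t\|_{k_{R_t}}>1000\varepsilon$ implies $V(P,R_t)>75\varepsilon^2$. With probability at least $1-\delta$, the point $\theta(P)$ therefore lies in more than half of the sets
$$
\Theta_t=\{\theta(P'):P'\in\mathcal P,\ \|P'-R_t\|_{k_{R_t}}\le1000\varepsilon\}.
$$
Let $\hat\theta$ be a point that lies in more than half of these sets, or an arbitrary point if there is none. It is measurable because $(R_t)_t$ takes countably many values. On the event above, $\hat\theta$ and $\theta(P)$ lie in a common set $\Theta_t$. Their distance is then at most $\omega(1000\varepsilon)+\eta$.

For $\bar\omega$, a single kernel serves all $R$, and the protocol is non-interactive. ∎

**Proof of Corollary 4.6.** The function $H$ is non-increasing in $\varepsilon$. The first claim follows from Corollary 3.2 and Theorem 4.5 with $\varepsilon=15\varepsilon_n$.

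For the second, take $\varepsilon=15\varepsilon_n+5(K/(n\alpha^2))^{1/4}$. If $\varepsilon\le1$, then $H\le2K/\varepsilon^2$ by (4.5), and Theorem 4.5 applies. Otherwise both moduli at $1000\varepsilon$ equal the diameter of $\theta(\mathcal P)$, and a constant estimator suffices. ∎

**Proof of Remark 4.7.** The first example adapts the inner product bound of Chor and Goldreich (1988). Let $\mathcal X=\{1,2\}\times\{0,1\}^m$. Let $P_{a,b}$ put mass $1/2$ on each of $(1,a)$ and $(2,b)$, and let $\mathcal P_j=\{P_{a,b}:a\cdot b\equiv j \bmod 2\}$. Under the kernel $\mathbf 1\{x=y\}$, distinct members are at least $1/\sqrt2$ apart. Hence $\Gamma\ge1/3$, and clearly $H\le2m$.

Let $a,b$ be independent and uniform. Condition on which individuals hold $(1,a)$ and which hold $(2,b)$. The density in (2.1) then has the form $F(z,a)F'(z,b)$. Orthogonality of the Hadamard matrix gives
$$
\big|\mathbb E_{a,b}(-1)^{a\cdot b}F(z,a)F'(z,b)\big|\le2^{-m/2}\Big(\mathbb E_{a,b}\prod_iq_i(z,x_i)^2\Big)^{1/2}.
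$$
The range of $q_i$ implies $q_i^2\le2q_i\cosh\alpha-1$. By (2.1), every product of a subset of the $q_i$ has $\lambda$-integral one. Therefore
$$
\int\prod_iq_i^2\,d\lambda\le(2\cosh\alpha-1)^n\le e^{2n\alpha^2}.
$$
A $\pm1$-valued test with errors at most $1/8$ has correlation at least $3/4$ with $(-1)^{a\cdot b}$. It follows that $3/4\le2^{-m/2}e^{n\alpha^2}$, which gives $n\ge m/(C\alpha^2)$.

For the second example, let $\mathcal X$ be the disjoint union of $\{1,\dots,m\}$ and $\{\pm1\}^m$, and let $\nu$ be uniform on the latter. For $a\le m$ and $b=\pm1$, let $P_{a,b}$ be the equal mixture of the point mass at $a$ and $(1+bx_a)\nu$. Put $\theta(P_{a,b})=b$.

Given $R$, let $a^*$ maximize $R\{a\}$. With orthonormal $e_0,\dots,e_m$, take $\phi(a)=e_a$ and $\phi(x)=x_{a^*}e_0$. For $a\ne a^*$,
$$
\|P_{a,b}-R\|_k^2\ge(\tfrac12-R\{a\})^2+R\{a^*\}^2\ge\tfrac18,
$$
while $\|P_{a^*,1}-P_{a^*,-1}\|_k=1$. Hence $\omega(1/3)=0$. For any fixed kernel, Bessel's inequality gives $\sum_a\|P_{a,1}-P_{a,-1}\|_k^2\le1$. Hence $\bar\omega(m^{-1/2})=2$. ∎

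**Proof of Proposition 4.8.** We first construct an estimator with values in a $D$-doubling model. It applies the minimum distance rule of Yatracos (1985) at successive scales. Fix $J\ge0$, put $r_j=2^{-j}$, and start from any $\hat P_0$ in the model.

At stage $j<J$, cover the ball of radius $r_j$ around $\hat P_j$ by $D$ balls of radius $r_j/8$. For each pair of centers, choose a set $A$ that attains their total variation distance. Estimate $P(A)$ from $\lceil512z_0^24^j\log(2D^22^{J-j}/\delta)\rceil$ answers to the question $\mathbf 1_A$. Let $\hat P_{j+1}$ be the center whose largest deviation from these estimates is least.

By Hoeffding's inequality, with probability at least $1-\delta$, all estimates at every stage $j$ are accurate to $r_j/16$. Suppose this holds and $d_{TV}(\hat P_j,P)\le r_j$. Some center $S$ is within $r_j/8$ of $P$, so its deviation is at most $3r_j/16$. Hence $d_{TV}(\hat P_{j+1},S)\le3r_j/8$, and $d_{TV}(\hat P_{j+1},P)\le r_{j+1}$.

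Thus $d_{TV}(\hat P_J,P)\le2^{-J}$, at a total cost of at most $C_D4^J\alpha^{-2}\log(1/\delta)$ individuals.

For (ii), use $\theta(\hat P_J)$ with the largest affordable $J$. For (i), let $\beta=\frac12\inf_{P_0}\gamma(P_0,\mathcal P_1)$, and compute $\hat P_J\in\mathcal P_0$ with $\delta/2$ and the least $J$ such that $2^{-J}\le\beta/800$. Then run the test of Theorem 4.2 with parameter $\beta$, error $\delta/2$ and null hypothesis $\hat P_J$. It is valid by (4.2) and (4.3). The lower bounds follow from Corollary 3.2 and Proposition 2.1. ∎

## Appendix B. Proof of Theorem 6.1

Here the constants may depend on the parameters named in the theorem.

### B.1. Kolmogorov–Smirnov distance

Let $D(P)=\sup_B|P(B)-U(B)|$, where $B$ ranges over products of arcs in $\mathbb T^d$. This quantity is translation invariant and within a factor $4^d$ of the Kolmogorov–Smirnov distance on $[0,1)^d$. It therefore suffices to treat $\mathcal P_1=\{P:D(P)\ge\rho\}$.

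With $r(\xi)=\prod_i\max(1,|\xi_i|)$, the Erdős–Turán–Koksma inequality states that
$$
D(P)\le C_d\Big(\frac1M+\sum_{0<|\xi|_\infty\le M}\frac{|\hat P(\xi)|}{r(\xi)}\Big).
$$
See Drmota and Tichy (1997) for empirical measures; the general case follows by the Glivenko–Cantelli theorem. Take $M=\lceil2C_d/\rho\rceil$, and let $w_\xi$ be proportional to $1/r(\xi)$ on the range of summation. The normalizing sum is $O(\log^dM)$. By the Cauchy–Schwarz inequality, $\|P-U\|_{k_w}\gtrsim\rho/\log^d(1/\rho)$ on $\mathcal P_1$.

Conversely, let $M=\lfloor\rho^{-1/(2d)}\rfloor$, $A=\rho\,(2\pi/\log M)^d$ and
$$
f(x)=A\prod_{i=1}^d\sum_{m=1}^M\sin(2\pi mx_i).
$$
For small $\rho$ we have $|f|\le AM^d\le1$. The integral of $f$ over $[0,1/2]^d$ is $A\big(\sum_{m\le M,\ m\text{ odd}}1/(\pi m)\big)^d\ge\rho$. Since $|\hat f|\le A$, Lemma 5.1(i) gives $\gamma\le A$.

### B.2. Wasserstein distance

Rescale the cube to $[0,1/2]^d$, which embeds isometrically in $\mathbb T^d$. For $\sigma=P-P_0$ we have the smoothing inequality (cf. Bobkov and Ledoux, 2021)
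$$
W_1(P,P_0)\le\frac{C_d}M+\Big(\sum_{0<|\xi|_\infty\le M}\frac{|\hat\sigma(\xi)|^2}{|\xi|^2}\Big)^{1/2}.
$$
Indeed, convolving a 1-Lipschitz function with a product of Jackson kernels changes it by at most $C_d/M$. The result is a trigonometric polynomial $h$ of degree at most $M$ in each variable, with $\sum|\xi|^2|\hat h(\xi)|^2\le1$.

Take $M=\lceil2C_d/\rho\rceil$ and $w_\xi$ proportional to $|\xi|^{-2}$. Then $\gamma^{-2}\lesssim\rho^{-2}\sum_{0<|\xi|_\infty\le M}|\xi|^{-2}$. The sum has order $1$, $\log M$ or $M^{d-2}$, according as $d=1$, $d=2$ or $d\ge3$.

For the converse with $d=1$, move a mass of order $\rho$ to an endpoint and use $\|\sigma\|_k\le\|\sigma\|_1$.

For $d\ge2$, the empirical measure satisfies $\mathbb EW_1(P_m,P_0)\gtrsim a_m$. Here $a_m=\sqrt{\log m/m}$ if $d=2$ (Ajtai, Komlós and Tusnády, 1984), and $a_m=m^{-1/d}$ if $d\ge3$, by a volume argument. By the Efron–Stein inequality, the variance is $O(1/m)=o(a_m^2)$. Lemma 5.1(ii) therefore applies for an $m$ with $a_m\asymp\rho$, and gives the matching bound.

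### B.3. Smooth alternatives in $L_p$

Let $f=\sum_{j\ge0}f_j$ be a Littlewood–Paley decomposition. Thus $\hat f_j$ is supported on $\{|\xi|_\infty\le2^{j+1}\}$, $|\hat f_j|\le|\hat f|$, and $\|f_j\|_\infty\le C2^{-js}$. Let $k_j$ have uniform weights on this set of frequencies, and put $b_j=\|fU\|_{k_j}$. Then
$$
\|f_j\|_2\lesssim2^{jd/2}b_j,\qquad\|f_j\|_\infty\lesssim\min\{2^{jd}b_j,\,2^{-js}\}. \tag{B.1}
$$

*Kernels for $2<p\le p^*$.* Choose $J$ with $2^{-Js}\asymp\rho$ such that $\sum_{j>J}C2^{-js}\le\rho/2$. The bounded function $S=\sum_{j\le J}|f_j|$ then has $\|S\|_p\ge\rho/2$.

At a point where $S>0$, let $I\ge0$ be minimal with $\sum_{j>I}C2^{-js}\le S/2$. Then $2^{Is}\lesssim1/S$, and the Cauchy–Schwarz inequality gives
$$
\frac{S^2}4\le\sum_{j\le I}2^{js(p-2)}\sum_{j\le J}2^{-js(p-2)}f_j^2\lesssim S^{2-p}\sum_{j\le J}2^{-js(p-2)}f_j^2 .
$$
Multiply by $S^{p-2}$, integrate, and use (B.1). This yields $\rho^p\lesssim\sum_{j\le J}2^{js(p^*-p)}b_j^2$. The corresponding convex combination of the $k_j$ shows that
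$$
\gamma^{-2}\lesssim\rho^{-p}\sum_{j\le J}2^{js(p^*-p)} .
$$
This has order $\rho^{-p^*}$ if $p<p^*$, and $\rho^{-p^*}\log(1/\rho)$ if $p=p^*$. The case $p\le2$ follows because $\|f\|_p$ is non-decreasing in $p$.

*Kernels for $p>p^*$.* From (B.1) and $\|f_j\|_p\le\|f_j\|_\infty^{1-2/p}\|f_j\|_2^{2/p}$,
$$
\|f_j\|_p\lesssim\min\big\{2^{jd(1-1/p)}b_j,\ 2^{-js(1-p^*/p)}b_j^{2/p}\big\}.
$$
Fix $0<\eta<\min\{d(1-1/p),\,s(1-p^*/p)\}$. Let $k$ be the mixture of the $k_j$ with weights proportional to $2^{-2\eta|j-J|}$. If $\|fU\|_k\le2^{-J(s+d)}$, then $b_j\lesssim2^{\eta|j-J|-J(s+d)}$.

Summing the first bound over $j\le J$ and the second over $j>J$ gives $\|f\|_p\le C2^{-J(s+d/p)}$. Take the least $J$ for which this is below $\rho$. Then $\gamma\ge2^{-J(s+d)}\asymp\rho^{(s+d)/(s+d/p)}$.

*Priors.* Let $\psi\ne0$ be smooth, with integral zero and compact support in $(0,1)^d$. For a set $A\subseteq\{0,\dots,2^j-1\}^d$ of size $m$ and independent random signs $\zeta_a$, put
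$$
f(x)=2^{-js}\sum_{a\in A}\zeta_a\,\psi(2^jx-a).
$$
After scaling $\psi$ by a small constant, all such $f$ and their translates lie in the Hölder ball and satisfy $|f|\le1$. Moreover,
$$
\|f\|_p=2^{-js}(m2^{-jd})^{1/p}\|\psi\|_p,\qquad\mathbb E|\hat f(\xi)|^2=m\,2^{-2j(s+d)}|\hat\psi(2^{-j}\xi)|^2 .
$$
Apply Lemma 5.1(i) with the largest $j$ for which $\|f\|_p\ge\rho$. The choice $m=2^{jd}$ gives $\gamma^2\lesssim\rho^{p^*}$. The choice $m=1$ gives $\gamma^2\lesssim\rho^{2(s+d)/(s+d/p)}$.

If $p=p^*$, let $\mu_j=(\rho/\|\psi\|_p)^p\,2^{2j(s+d)}$. The number of indices $j$ with $1\le\mu_j\le2^{jd}$ has order $\log(1/\rho)$. For each of them, $m=\lceil\mu_j\rceil$ gives $\|f\|_p\ge\rho$ and $\mathbb E|\hat f(\xi)|^2\lesssim\rho^{p^*}|\hat\psi(2^{-j}\xi)|^2$.

Since $|\hat\psi(u)|\lesssim\min(|u|,|u|^{-1})$, the sum $\sum_j|\hat\psi(2^{-j}\xi)|^2$ is bounded uniformly in $\xi$. Drawing $j$ uniformly from these indices therefore gives $\gamma^2\lesssim\rho^{p^*}/\log(1/\rho)$. ∎

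## References

Acharya, J., Canonne, C. L., Liu, Y., Sun, Z. and Tyagi, H. (2022). Interactive inference under information constraints. *IEEE Trans. Inform. Theory* 68.

Acharya, J., Canonne, C. L. and Tyagi, H. (2020). Inference under information constraints I: Lower bounds from chi-square contraction. *IEEE Trans. Inform. Theory* 66.

Ajtai, M., Komlós, J. and Tusnády, G. (1984). On optimal matchings. *Combinatorica* 4.

Amin, K., Joseph, M. and Mao, J. (2020). Pan-private uniformity testing. *COLT*.

Berrett, T. B. and Butucea, C. (2020). Locally private non-asymptotic testing of discrete distributions is faster using interactive mechanisms. *NeurIPS*.

Bobkov, S. G. and Ledoux, M. (2021). A simple Fourier analytic proof of the AKT optimal matching theorem. *Ann. Appl. Probab.* 31.

Braverman, M., Garg, A., Ma, T., Nguyen, H. L. and Woodruff, D. P. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. *STOC*.

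Butucea, C., Rohde, A. and Steinberger, L. (2023). Interactive versus noninteractive locally differentially private estimation: Two elbows for the quadratic functional. *Ann. Statist.* 51.

Chen, F. and Rakhlin, A. (2025). Decision making in changing environments: Robustness, query-based learning, and differential privacy. arXiv:2501.14928.

Chor, B. and Goldreich, O. (1988). Unbiased bits from sources of weak randomness and probabilistic communication complexity. *SIAM J. Comput.* 17.

Donoho, D. L. and Liu, R. C. (1991). Geometrizing rates of convergence, II. *Ann. Statist.* 19.

Drmota, M. and Tichy, R. F. (1997). *Sequences, Discrepancies and Applications*. Springer.

Dubois, A., Berrett, T. B. and Butucea, C. (2023). Goodness-of-fit testing for Hölder continuous densities under local differential privacy. In *Foundations of Modern Statistics*. Springer.

Duchi, J. C., Jordan, M. I. and Wainwright, M. J. (2018). Minimax optimal procedures for locally private estimation. *J. Amer. Statist. Assoc.* 113.

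Duchi, J. C. and Ruan, F. (2024). The right complexity measure in locally private estimation: It is not the Fisher information. *Ann. Statist.* 52.

Edmonds, A., Nikolov, A. and Ullman, J. (2020). The power of factorization mechanisms in local and central differential privacy. *STOC*.

Feldman, V. (2017). A general characterization of the statistical query complexity. *COLT*.

Foster, D. J., Kakade, S. M., Qian, J. and Rakhlin, A. (2021). The statistical complexity of interactive decision making. arXiv:2112.13487.

Gretton, A., Borgwardt, K. M., Rasch, M. J., Schölkopf, B. and Smola, A. (2012). A kernel two-sample test. *J. Mach. Learn. Res.* 13.

Ingster, Yu. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing Under Gaussian Models*. Springer.

Issartel, Y. (2026). Functional estimation under local differential privacy: General lower bounds and applications to entropy and power sums. arXiv:2611.25063.

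Joseph, M., Mao, J., Neel, S. and Roth, A. (2019). The role of interactivity in local differential privacy. *FOCS*.

Joseph, M., Mao, J. and Roth, A. (2020). Exponential separations in local differential privacy. *SODA*.

Kasiviswanathan, S. P., Lee, H. K., Nissim, K., Raskhodnikova, S. and Smith, A. (2011). What can we learn privately? *SIAM J. Comput.* 40.

Krivine, J.-L. (1977). Sur la constante de Grothendieck. *C. R. Acad. Sci. Paris* 284.

Liu, Y., Chang, X. and Hu, Q. (2026). Sharp critical rates for locally private distribution estimation. arXiv:2611.01289.

Maurey, B. (1974). Théorèmes de factorisation pour les opérateurs linéaires à valeurs dans les espaces $L^p$. *Astérisque* 11.

Rahimi, A. and Recht, B. (2007). Random features for large-scale kernel machines. *NIPS*.

Rohde, A. and Steinberger, L. (2020). Geometrizing rates of convergence under local differential privacy constraints. *Ann. Statist.* 48. arXiv:1805.01422.

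Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. *Ann. Statist.* 27.

Yatracos, Y. G. (1985). Rates of convergence of minimum distance estimators and Kolmogorov's entropy. *Ann. Statist.* 13.
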